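\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[margin=1.3in]{geometry}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Eb}{\overline{\mathbf{E}}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\curv}{\mathcal C}
\newcommand{\normals}{\mathcal N}
\newcommand{\dyad}{\mathcal D}
\newcommand{\ball}{\mathrm{Ball}}
\DeclareMathOperator{\osc}{osc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Infinite minimal surfaces in first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

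\begin{abstract}
Furstenberg's question on bigeodesics is the planar case of a question that makes sense in every dimension: does a disordered ferromagnet have non-constant ground states, that is, infinite hypersurfaces of minimal random weight? In the plane the answer is now known to be no. We prove that in every dimension $d\ge3$ the answer is yes for isotropic continuum media of finite range with weights bounded away from zero and infinity, however strong the disorder. In particular this holds in three dimensions, where minimal surfaces are expected to be rough. We obtain the same conclusion for independent couplings on $\Z^d$, under a curvature assumption on the surface tension that we do not verify. The surfaces are found by a second moment argument over their normal directions, which rests on a bound for their roughness at all scales.
\end{abstract}

\maketitle

\section{Introduction}

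Assign random weights to the edges of $\Z^2$. A bigeodesic is a doubly infinite path each of whose finite segments has minimal weight. Furstenberg asked whether such paths exist~\cite{kesten86}, and the question has guided much of the work on infinite geodesics in first-passage percolation~\cite{ADH}. Licea and Newman~\cite{LN} excluded bigeodesics in almost every fixed direction. Ahlberg and Hoffman~\cite{AH} excluded them in each fixed direction in which the asymptotic shape is differentiable, and solved the related midpoint problem. A recent preprint~\cite{OpenAI} rules out all bigeodesics for independent continuous weights, under a moment condition.

Much of the interest in this problem comes from statistical mechanics. By duality, bigeodesics correspond to the domain walls of non-constant ground states of the planar Ising ferromagnet with random couplings. In dimension $d\ge3$ a domain wall is a hypersurface, and one arrives at Kesten's higher dimensional version of first-passage percolation~\cite{kesten87}. There the question becomes whether there is an infinite hypersurface whose weight cannot be lowered by any local change.

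Bassan, Gilboa and Peled~\cite{BGP} proved that such surfaces exist in $\Z^d$ for $d\ge4$ when the couplings are sufficiently concentrated. They show that the surface with horizontal boundary values stays at bounded height. This method is not expected to work in three dimensions. There, minimal surfaces are predicted to be rough at any strength of disorder~\cite{HH}, and Bovier and K\"ulske~\cite{BK} proved a result of this kind for solid-on-solid models. In every dimension, translation covariant metastates are supported on constant ground states~\cite{WW}. Fluctuations of finite minimal surfaces are studied in~\cite{DG,DEHP}, and infinite minimal surfaces in periodic media were constructed in~\cite{CL}. As far as we know, existence has remained open for three-dimensional media with short range disorder, and for strong disorder in higher dimensions.

We show that roughness does not prevent existence. The reason can be seen from the counting heuristic that predicts the absence of bigeodesics in the plane (see~\cite[Section~4.5]{ADH}). Suppose that a minimal surface with planar boundary values at distance $L$ deviates from its plane by $L^\xi$. For a given normal direction, some such surface visits the origin with probability about $L^{-\xi}$. About $L^{(d-1)(1-\xi)}$ normal directions can be told apart. So the expected number of surfaces through the origin is
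\[
L^{d-1-d\xi}.
\]
For $d=2$ and $\xi=2/3$ this tends to zero. For $d=3$ it tends to infinity as soon as $\xi<2/3$, and simulations give $\xi\approx0.41$~\cite{Middleton}. One should therefore look for infinite surfaces whose normal is chosen after the weights have been seen. There is a deterministic analogue. A planar set containing a line in every direction can have measure zero, but a subset of $\R^3$ containing a plane in every direction cannot~\cite{Marstrand,Falconer}.

Our proof makes this count rigorous in two steps. We first bound the roughness by the exponent $13/20$, at all scales simultaneously. The use of curvature and concentration for such a purpose goes back to Newman and Piza~\cite{NP} and Alexander~\cite{Alexander} in the case of paths. The additional difficulty for surfaces is that a piece of a surface has a boundary curve in place of two endpoints. We handle it by the convexity of the expected energy as a function of the boundary values, together with a coarse-graining in the spirit of~\cite{FFS,BGP}. In three dimensions the plain coarse-graining only reaches the critical value $2/3$, and we get below it by feeding the flatness of the surface back into the argument. The second step is an $L^2$ estimate, modelled on C\'ordoba's argument for the Kakeya problem~\cite{Cordoba}.

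We treat two models in parallel. One is the ferromagnet on $\Z^d$. The other is the rotationally invariant Riemannian model, whose geodesics are studied in~\cite{LW,BSS}. For the latter our results are unconditional. On the lattice, the existence theorem is conditional on curvature of the surface tension, as are many results on lattice geodesics.

\section{Statement of results}

We assume throughout that $d\ge3$. For $z\in\Z^d$ we call $C_z=z+[0,1)^d$ a {\bf cell}, and we call the common face of two neighbouring cells a {\bf plaquette}. A function on $\R^d$ is {\bf cubical} if it is constant on each cell. We identify it with a function on $\Z^d$.

In the {\bf lattice model} each plaquette carries the coupling of the edge dual to it, the function $\rho$ records these couplings, and the admissible functions are the cubical ones. In the {\bf isotropic model} $\rho$ is a continuous random field with a rotation invariant law, and the admissible functions are those of locally bounded variation. The precise assumptions are {\bf A1} and {\bf A2} of Section~\ref{sec:background}. In both models the energy of an admissible function $f$ in a Borel set $A$ is
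\[
H(f;A):=\int_A\rho\,d|Df|.
\]
When $f$ is the indicator of a set, this is the weighted area of the part of its boundary that lies in $A$.

\begin{define}
An admissible function $u:\R^d\to\{0,1\}$ is a {\bf ground state in} an open set $U$ if $H(u;A)\le H(u';A)$ for every compact $A\subseteq U$ and every admissible $u':\R^d\to\{0,1\}$ that equals $u$ outside $A$. When $U=\R^d$ we call $u$ a {\bf ground state}.
\end{define}

In the lattice model this says that $2u-1$ is a ground state of the Ising ferromagnet. In the isotropic model it says that the boundary of $\{u=1\}$ is area minimizing for the Riemannian metric $\rho^{2/(d-1)}|dx|^2$.

We say that a ground state $u$ has {\bf normal} $p\in S^{d-1}$ if
\[
\int_{[-r,r]^d}\big|u(y)-\one_{\{p\cdot y>0\}}\big|\,dy=O(r^{d-1/3})\quad\text{as }r\to\infty.
\]
Such a ground state is not constant, and it has only one normal. Let $\normals$ be the random set of normals of ground states, and let $\dim$ denote Hausdorff dimension.

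\begin{theorem}\label{thm:isotropic}
In the isotropic model, for every $d\ge3$, there are almost surely uncountably many non-constant ground states. More precisely, almost surely every non-empty open set $O\subseteq S^{d-1}$ satisfies
\[
\dim(\normals\cap O)\ge d-1-\tfrac{33}{17}>0.
\]
\end{theorem}

Let $\tau:\R^d\to[0,\infty)$ be the surface tension of the model. It is a norm, and we recall its definition in Section~\ref{sec:tension}. For $c_0>0$, let $\curv(c_0)$ be the set of $p\in S^{d-1}$ for which there is $w\in\R^d$ with $w\cdot p=\tau(p)$ and
\begin{equation}\label{eq:curved}
\tau(q)-w\cdot q\ge c_0\big(|q|-p\cdot q\big)\quad\text{for all }q\in\R^d.
\end{equation}
The sets $\curv(c_0)$ are compact. Their union $\curv$ is the set of {\bf directions of curvature}.

\begin{theorem}\label{thm:lattice}
Consider the ferromagnet on $\Z^d$, $d\ge3$, with i.i.d.\ couplings bounded away from zero and infinity. If $\dim\curv\ge2$, then there are almost surely uncountably many non-constant ground states.
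\end{theorem}

The assumption holds if there is a single open set of directions on which $\tau$ is $C^2$ with Hessian of rank $d-1$. It also holds if $\tau$ is $C^{1,1}$ away from the origin; see Remark~\ref{rem:curvature}. So the ferromagnet on $\Z^3$ can fail to have non-constant ground states only if its surface tension is singular. Both theorems are cases of the following one.

\begin{theorem}\label{thm:general}
In either model, let $O\subseteq S^{d-1}$ be open with $\dim(\curv\cap O)>33/17$. Then, almost surely,
\[
\dim(\normals\cap O)\ge\dim(\curv\cap O)-\tfrac{33}{17}.
\]
\end{theorem}

The main input is the next estimate, which makes no assumption on the size of $\curv$. Let $Q_L=[-L,L)^d$, and let $\ell_p$ be the cubical function with $\ell_p(z)=p\cdot z$ for $z\in\Z^d$. Let $u_{p,t}$ minimize the energy in $\overline{Q_L}$ among the admissible $\{0,1\}$-valued functions that equal $\one_{\{\ell_p>t\}}$ outside $Q_L$.

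\begin{theorem}\label{thm:rough}
In either model, for every $c_0>0$ there is $C<\infty$ such that for all $p\in\curv(c_0)$ and all powers of two $L\ge8$,
\[
\frac1{4dL}\int_{-2dL}^{2dL}\E\int_{Q_L}\big|u_{p,t}(y)-\one_{\{p\cdot y>t\}}\big|\,dy\,dt\le CL^{d-1}\cdot L^{13/20}.
\]
\end{theorem}

Section~\ref{sec:background} fixes the assumptions and collects standard facts, and Section~\ref{sec:planar} sets up the surfaces $u_{p,t}$. In Section~\ref{sec:expected} we compare their energy with the expected energy of their pieces. We use this in Section~\ref{sec:flat} to prove flatness at all scales, and with it Theorem~\ref{thm:rough}. Section~\ref{sec:geometric} contains the deterministic $L^2$ estimate. The existence theorems are proved in Section~\ref{sec:existence}, and Section~\ref{sec:open} lists open problems.

\section{Background on model and assumptions}\label{sec:background}

We fix $\Lambda\ge1$ and assume one of the following.
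\begin{enumerate}
\item[{\bf A1}] (Lattice model.) The function $\rho$ is constant on each plaquette, and these constants are i.i.d.\ with values in $[1,\Lambda]$.
\item[{\bf A2}] (Isotropic model.) The field $\rho:\R^d\to[1,\Lambda]$ is continuous and its law is invariant under rotations. There are i.i.d.\ variables $(\omega_z)_{z\in\Z^d}$ and $R_0<\infty$ such that, for each $z$, the restriction of $\rho(z+\cdot)$ to $[0,1]^d$ is a fixed measurable function of $(\omega_{z+y})_{|y|\le R_0}$.
\end{enumerate}
The lattice model also has a representation by i.i.d.\ variables $\omega_z$ as in {\bf A2}. An example of {\bf A2} is $\rho(x)=\psi\big(\sum_{y\in\Pi}\varphi(|x-y|)\big)$, where $\Pi$ is a homogeneous Poisson process, $\varphi$ is continuous with compact support, and $\psi:\R\to[1,\Lambda]$ is continuous.

We write $X\lesssim Y$ for $X\le CY$. Constants $c,C$ may depend on $d$, $\Lambda$, $R_0$ and $c_0$, but never on the scales or on $p$ and $t$. We use the basic theory of functions of bounded variation and sets of finite perimeter (see e.g.~\cite{Maggi}): compactness, lower semicontinuity, and the coarea, trace, Poincar\'e and isoperimetric inequalities. Under {\bf A1} the facts we need reduce to elementary statements about finite graphs.

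\subsection{Boundary value problems}

A {\bf box} $B$ is a rectangle made of cells. We write $\partial B$ for the set of $z\in\Z^d$ such that $C_z$ is outside $B$ and shares a face with it. For cubical $g$ let
\[
T(B,g):=\min\big\{H(f;\overline B):f\text{ admissible, }f=g\text{ outside }B\big\},
\]
and let
\[
\Phi(B,g):=\E\,T(B,g),\qquad N(B,g):=Dg(\overline B)\in\R^d.
\]
These depend on $g$ only through its values on $\partial B$, and we set them equal to zero if $B$ is empty. Every competitor $f$ has $Df(\overline B)=N(B,g)$. We stress that $\Phi(B,\cdot)$ is a \emph{deterministic} function, which we shall evaluate at random arguments.

The function $T(B,\cdot)$ is convex, positively homogeneous and unchanged by adding constants. It satisfies
\begin{equation}\label{eq:lipschitz}
|T(B,g)-T(B,g')|\le\Lambda\sum_{z\in\partial B}|g(z)-g'(z)|.
\end{equation}
The same is true of $\Phi(B,\cdot)$. By the coarea formula,
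\begin{equation}\label{eq:coarea}
\int_\R T(B,\one_{\{g>t\}})\,dt\le T(B,g).
\end{equation}
If $g$ is $\{0,1\}$-valued, then the coarea formula also provides a $\{0,1\}$-valued minimizer, and we only consider minimizers of this kind.

\subsection{The surface tension}\label{sec:tension}

For $q\in\R^d$ define
\[
\tau(q):=\lim_{L\to\infty}\Phi(Q_L,\ell_q)/|Q_L|.
\]
To see that the limit exists, fill $Q_L$ with translates of $Q_M$ separated by single layers of cells. This gives
\[
\frac{\Phi(Q_L,\ell_q)}{|Q_L|}\le\frac{\Phi(Q_M,\ell_q)}{|Q_M|}+C|q|\Big(\frac1M+\frac ML\Big).
\]
The function $\tau$ is convex, even and homogeneous, and $|q|\le\tau(q)\lesssim|q|$. In particular the vector $w$ in~\eqref{eq:curved} satisfies $|w|\lesssim1$.

Under {\bf A2}, replacing the boundary values $\ell_q$ by $y\mapsto q\cdot y$ changes the minimum by $O(|q|L^{d-1})$. We may then fill $Q_L$ with rotated cubes instead, which shows that $\tau$ is rotation invariant. Hence $\tau$ is a multiple of the Euclidean norm, and
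\begin{equation}\label{eq:isotropy}
\curv=S^{d-1}\quad\text{under {\bf A2}}.
\end{equation}

\begin{remark}\label{rem:curvature}
Let $\mathcal W=\{w:w\cdot q\le\tau(q)\text{ for all }q\}$ be the Wulff shape. Condition~\eqref{eq:curved} says that $\mathcal W$ contains the ball of radius $c_0$ centred at $w-c_0p$. Almost every boundary point of a convex body is touched by an inscribed ball~\cite{McMullen}, so $\curv$ is never empty. If $\tau$ is $C^{1,\alpha}$ away from the origin, then the $\alpha$-H\"older map $\nabla\tau$ sends $\curv$ onto a set of full measure in the boundary of $\mathcal W$. Hence $\dim\curv\ge\alpha(d-1)$ in that case.
\end{remark}

\subsection{Density and concentration estimates}

\begin{lemma}\label{lem:density}
\begin{enumerate}[(a)]
\item Let $g$ be $\{0,1\}$-valued and let $u$ be a minimizer for $T(B,g)$. If $B'\subseteq B$ is a box with sides at most $r$, then $H(u;\overline{B'})\lesssim r^{d-1}$.
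\item Let $A$ be the interior of a cube made of cells, let $r\ge1$ be an integer, and let $A_r$ be the open $r$-neighbourhood of $A$ in the maximum norm. Suppose that $u$ is a ground state in $A_r$ and is not almost everywhere constant on $A$. Then $\{u=0\}$ and $\{u=1\}$ both have volume at least $cr^d$ in $A_r$, and $|Du|(A_r)\ge cr^{d-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), compare $u$ with the function obtained by setting $u=0$ on $B'$.

For (b), let $V(s)$ be the volume of $\{u=1\}\cap A_s$, so that $V(0)>0$. Compare $u$ with the function obtained by setting $u=0$ on $A_s$, and apply the isoperimetric inequality to $\{u=1\}\cap A_s$. Under {\bf A2} this gives $V(s)^{1-1/d}\lesssim V'(s)$ for almost every $s\in(0,r)$. Under {\bf A1} it gives $V(s)^{1-1/d}\lesssim V(s+1)-V(s)$ for $s=0,\dots,r-1$, and $V(0)\ge1$. In both cases $V(r)\ge cr^d$. The same argument applies to $1-u$, and the relative isoperimetric inequality in $A_r$ gives the last claim.
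\end{proof}

We use Talagrand's convex distance inequality in the following form~\cite{Talagrand,McDiarmid}. Let $F$ be a function of finitely many independent variables. Suppose that for each $\omega$ there are numbers $a_z\ge0$, with $\sum a_z^2\le\sigma^2$, such that $F(\omega')\le F(\omega)+\sum_{z:\omega'_z\ne\omega_z}a_z$ for all $\omega'$. Then $F$ differs from its median by more than $\lambda$ with probability at most $4e^{-\lambda^2/4\sigma^2}$.

\begin{lemma}\label{lem:concentration}
If $B$ is a box with sides at most $r$ and $g$ is deterministic and $\{0,1\}$-valued, then for all $\lambda\ge0$,
\[
\P\big(|T(B,g)-\Phi(B,g)|>\lambda r^{(d-1)/2}\big)\le Ce^{-c\lambda^2}.
\]
\end{lemma}

\begin{proof}
Given $\omega$, take a minimizer $u$. Let $a_z$ be $\Lambda$ times the $|Du|$-measure of the part of $\overline B$ on which $\rho$ can depend on $\omega_z$. Using $u$ as a competitor for $\omega'$ gives the required inequality. By Lemma~\ref{lem:density}(a) we have $a_z\lesssim1$ and $\sum a_z\lesssim r^{d-1}$. So we may take $\sigma^2=Cr^{d-1}$.
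\end{proof}

\subsection{A note on compactness and measurability}\label{sec:compact}

Let $\rho_n\to\rho$ locally uniformly, and let $u_n$ be a ground state in $U$ for $\rho_n$. Then a subsequence of $(u_n)$ converges in $L^1_{\rm loc}(U)$ to a ground state in $U$ for $\rho$. This is immediate under {\bf A1}. Under {\bf A2} it is the usual compactness theorem for minimal boundaries (see~\cite[Chapter~21]{Maggi}), whose proof only needs $\rho$ to be continuous and bounded away from $0$ and $\infty$.

For each of the finitely many $\{0,1\}$-valued boundary conditions on a box, we fix a measurable choice of minimizer. Then $u_{p,t}$ is jointly measurable in $(\omega,p,t)$.

\section{Minimal surfaces with planar boundary}\label{sec:planar}

Fix $p\in S^{d-1}$, a power of two $L\ge8$, and $t\in I_L:=[-2dL,2dL]$. Write $u_0=\one_{\{\ell_p>t\}}$ and $u=u_{p,t}$. We let $\Eb$ denote expectation over both $\rho$ and an independent uniform choice of $t\in I_L$.

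We need two modifications of $u$. Let $\bar u$ be the cubical function of cell averages of $u$, so that $\bar u=u$ under {\bf A1}. Let $\tilde u$ equal $u$ on $Q_L$ and $\one_{\{p\cdot y>t\}}$ outside. By Lemma~\ref{lem:density}(a) and the Poincar\'e inequality on cells and on pairs of neighbouring cells,
\begin{equation}\label{eq:area}
H(u;\overline{Q_L})+|D\bar u|(\overline{Q_L})+\int|u-\bar u|\lesssim L^{d-1}.
\end{equation}

For a power of two $r\le L$, let $\dyad_r$ be the set of dyadic cubes of side $r$ that tile $Q_L$. We write $kD$ for the cube concentric with $D$ and $k$ times as large. Call $D\in\dyad_r$ {\bf marked} if $3D\not\subseteq Q_L$, or if $u$ is not almost everywhere constant on $3D$. Let $\mathcal M_r$ be the set of marked cubes in $\dyad_r$.

\begin{lemma}\label{lem:marked}
We have $|\mathcal M_r|\lesssim(L/r)^{d-1}$. Moreover, $\mathcal M_r$ belongs to a deterministic list of at most $\exp(C(L/r)^{d-1})$ subsets of $\dyad_r$, each of size $\lesssim(L/r)^{d-1}$.
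\end{lemma}

\begin{proof}
There are $\lesssim(L/r)^{d-1}$ cubes with $5D\not\subseteq Q_L$. Every other marked cube has $|Du|(5D)\ge cr^{d-1}$ by Lemma~\ref{lem:density}(b). So the first claim follows from~\eqref{eq:area}. The dyadic parent of a marked cube is marked. Given $\mathcal M_{2r}$, there are therefore at most $2^{2^d|\mathcal M_{2r}|}$ possibilities for $\mathcal M_r$. Multiply these bounds over the scales $r,2r,\dots,L$.
\end{proof}

We measure flatness by the distance to the best half-space with normal $p$. Let
\[
\osc(A):=\min_{a\in[-\infty,\infty]}\int_A\big|\tilde u(y)-\one_{\{p\cdot y>a\}}\big|\,dy,
\qquad
\beta(R):=\frac1{L^{d-1}R^d}\int_{\R^d}\osc\big(\ball(x,R)\big)\,dx,
\]
where $\ball(x,R)$ is the Euclidean ball. The integrand vanishes when the ball misses $Q_L$. One should think of $\beta(R)$ as the mean height of the surface as seen on scale $R$. We record three bounds:
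\begin{align}
\beta(R)&\lesssim R\qquad\text{for }R\le5dL,\label{eq:trivial}\\
\sum_{D\in\dyad_r}\osc(5D)&\lesssim L^{d-1}\beta(3dr),\label{eq:cubes}\\
\int_{Q_L}\big|u-\one_{\{p\cdot y>t\}}\big|&\lesssim L^{d-1}\beta(5dL).\label{eq:anchor}
\end{align}
The first follows from the Poincar\'e inequality, taking $a=\pm\infty$. The second holds because $5D\subseteq\ball(x,3dr)$ for $x\in D$.

For the third, translate $Q_L$ orthogonally to $p$ by a distance $3\sqrt dL$. This gives a cube $Q'$ disjoint from $Q_L$, on which $\tilde u=\one_{\{p\cdot y>t\}}$. The integral of $|\one_{\{p\cdot y>a\}}-\one_{\{p\cdot y>t\}}|$ is the same over $Q_L$ as over $Q'$. So the left side of~\eqref{eq:anchor} is at most $\osc(Q_L\cup Q')$, and $Q_L\cup Q'\subseteq\ball(x,5dL)$ for all $x\in Q_L$.

\section{Properties of the expected energy}\label{sec:expected}

This section contains two statements about $\Phi$, which we give before their proofs. The first is a lower bound for arbitrary boundary values. It has no error term.

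\begin{prop}\label{prop:lower}
For every box $B$ and every cubical $g$ we have $\Phi(B,g)\ge\tau(N(B,g))$.
\end{prop}

The second says that the pieces of $u$ are on average not much cheaper than they would be in a fresh environment with the same boundary values. For a power of two $r\le L$ and $x\in\Z^d$, let
\[
B_x:=\big(x+[0,r)^d\big)\cap Q_L,
\qquad
\Psi_r:=r^{-d}\sum_{x\in\Z^d}\Phi(B_x,\bar u).
\]

\begin{prop}\label{prop:fresh}
For powers of two $s\le r\le L$,
\[
\Eb\,\Psi_r\le\Eb\,H(u;\overline{Q_L})+CL^{d-1}\eps(r,s),
\quad\text{where}\quad
\eps(r,s):=\frac{1+\Eb\beta(3ds)}{r}+\sqrt{\frac{\log2r}{rs^{d-2}}}.
\]
\end{prop}

\subsection{Proof of Proposition~\ref{prop:lower}}

We superpose the minimizers of all translates of the problem. Write $N=N(B,g)$ and $g_x=g(\cdot-x)$, and let $f_x$ be a minimizer for $T(B+x,g_x)$. Consider the sum, over $x\in\Z^d$, of the restrictions of $Dg_x$ to $\overline B+x$. It gives mass $N_ie_i$ to every plaquette orthogonal to $e_i$, and hence it equals $D\ell_N$. Therefore the function
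\[
F:=\ell_N+\sum_{x\in\Z^d\cap Q_M}(f_x-g_x)
\]
satisfies
\[
DF=\sum_{x\in\Z^d\cap Q_M}Df_x\big|_{\overline B+x}+\sum_{x\in\Z^d\setminus Q_M}Dg_x\big|_{\overline B+x}.
\]
Choose $k$ with $B\subseteq Q_k$. Then $F=\ell_N$ outside $Q_{M+k}$, and the second sum has mass $O(M^{d-1})$ in $\overline{Q_{M+k}}$ as $M\to\infty$. So
\[
T(Q_{M+k},\ell_N)\le\sum_{x\in\Z^d\cap Q_M}T(B+x,g_x)+O(M^{d-1}).
\]
Take expectations, divide by $|Q_M|$, and let $M\to\infty$.\qed

\subsection{Proof of Proposition~\ref{prop:fresh}}

We argue for fixed $t$, and average over $t$ at the end.

\smallskip
\emph{Step 1: Cutting the surface.}
Use the function equal to $u$ on $B_x$ and to $\bar u$ elsewhere as a competitor. By the trace and Poincar\'e inequalities on cells,
\[
T(B_x,\bar u)\le H(u;\overline{B_x})+C\sum_{z\in\partial B_x}|Du|(\operatorname{int}C_z).
\]
Cells outside $Q_L$ contribute nothing to the sum. A point lies in $\overline{B_x}$ for at most $(r+1)^d$ values of $x$, and a cell of $Q_L$ lies in $\partial B_x$ for at most $2dr^{d-1}$ values. With~\eqref{eq:area} we obtain
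\begin{equation}\label{eq:step1}
r^{-d}\sum_xT(B_x,\bar u)\le H(u;\overline{Q_L})+CL^{d-1}/r.
\end{equation}

\smallskip
\emph{Step 2: Simplifying the boundary values.}
Define a cubical $\{0,1\}$-valued function $g$ as follows. Outside $Q_L$ let $g=u_0$. On each $D\in\dyad_s$, let $g$ be a best $L^1(D)$ approximation of $u$ among the functions $\one_{\{\ell_p>a\}}$ with $a\in\Z\cup\{\pm\infty\}$. These functions have $\lesssim s$ different restrictions to $D$.

On unmarked cubes $g=u$. On a marked cube the error is at most $\osc(D)+Cs^{d-1}$. By Lemma~\ref{lem:marked} and~\eqref{eq:cubes},
\[
\sum_z|\bar u(z)-g(z)|\le\int|u-g|\lesssim L^{d-1}\big(1+\beta(3ds)\big).
\]
By~\eqref{eq:lipschitz}, replacing $\bar u$ by $g$ therefore changes both $\Psi_r$ and the left side of~\eqref{eq:step1} by at most $CL^{d-1}(1+\beta(3ds))/r$. It remains to show that
\begin{equation}\label{eq:goal}
\E\Big[r^{-d}\sum_x\big(\Phi(B_x,g)-T(B_x,g)\big)\Big]\lesssim L^{d-1}\sqrt{\frac{\log2r}{rs^{d-2}}}.
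\end{equation}

\smallskip
\emph{Step 3: Counting boundary values.}
Let $n_x$ be the number of cubes in $\mathcal M_s$ that meet $\partial B_x$. If $n_x=n$, then the restriction of $g$ to $\partial B_x$ belongs to a deterministic list $\mathcal G(x,n)$ of at most $(2r)^{C(n+1)}$ functions with values in $\{0,1\}$.

To see this, note first that $g$ is deterministic outside $Q_L$. Along each face of $B_x$, the cubes of $\dyad_s$ that meet $\partial B_x$ form a rectangular array. We specify which of them are marked, and the restriction of $g$ to each marked one. Neighbouring unmarked cubes carry the same constant value of $g$, and the unmarked cubes of an array form at most $2dn+1$ connected components. We specify one bit for each component.

Let
\[
X_x:=\sup_{n\ge0}\ \max_{g'\in\mathcal G(x,n)}\Big(r^{-(d-1)/2}\big(\Phi(B_x,g')-T(B_x,g')\big)-C_1\sqrt{(n+1)\log2r}\Big)_+.
\]
If $C_1$ is large enough, then Lemma~\ref{lem:concentration} and a union bound give $\P(X_x>\lambda)\le Cr^{-d}e^{-c\lambda^2}$. For $D\in\dyad_r$ let $Y_D:=\max\{X_x:B_x\cap D\ne\varnothing\}$. This is a maximum over at most $(2r)^d$ values of $x$, so $\P(Y_D>\lambda)\le Ce^{-c\lambda^2}$. Moreover, $Y_D$ depends only on the variables $\omega_z$ within distance $Cr$ of $D$.

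\smallskip
\emph{Step 4: Summing along the surface.}
Let $\mathcal X$ be the set of $x$ such that $B_x$ meets a cube of $\mathcal M_r$. For other $x$ with $B_x\neq\varnothing$, the function $g$ is constant on $\partial B_x$, so $\Phi(B_x,g)=T(B_x,g)=0$. The quantity inside the expectation in~\eqref{eq:goal} is thus at most
\begin{equation}\label{eq:twoterms}
Cr^{(d-1)/2}\Big(r^{-d}\sqrt{\log2r}\sum_{x\in\mathcal X}\sqrt{n_x+1}+\sum_{D\in\mathcal M_r}Y_D\Big).
\end{equation}

A cube of $\dyad_s$ meets $\partial B_x$ for $\lesssim sr^{d-1}$ values of $x$. So Lemma~\ref{lem:marked} gives $|\mathcal X|\lesssim rL^{d-1}$ and $\sum_xn_x\lesssim L^{d-1}r^{d-1}s^{2-d}$. By the Cauchy--Schwarz inequality,
\[
\sum_{x\in\mathcal X}\sqrt{n_x+1}\lesssim L^{d-1}r^{d/2}s^{-(d-2)/2}.
\]
Hence the first term of~\eqref{eq:twoterms} obeys the bound in~\eqref{eq:goal}.

For the second term we argue as for greedy lattice animals~\cite{CGGK}. The variables $Y_D$ split into a bounded number of classes, each consisting of independent variables. By H\"older's inequality, $\E\exp(\sum_{D\in\mathcal M}Y_D)\le e^{C|\mathcal M|}$ for every deterministic $\mathcal M\subseteq\dyad_r$. Summing over the list in Lemma~\ref{lem:marked} and using Jensen's inequality, we get
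\[
\E\sum_{D\in\mathcal M_r}Y_D\le\log\sum_{\mathcal M}\E\exp\Big(\sum_{D\in\mathcal M}Y_D\Big)\lesssim(L/r)^{d-1}.
\]
The second term of~\eqref{eq:twoterms} therefore has expectation $\lesssim L^{d-1}r^{-(d-1)/2}$. Since $s\le r$, this proves~\eqref{eq:goal}.\qed

\section{Flatness at all scales}\label{sec:flat}

From now on $p\in\curv(c_0)$, and $w$ is as in~\eqref{eq:curved}. The goal of this section is the following estimate. Together with~\eqref{eq:anchor} it proves Theorem~\ref{thm:rough}.

\begin{prop}\label{prop:flat}
For all $1\le R\le5dL$ we have $\Eb\beta(R)\lesssim R^{13/20}$.
\end{prop}

We first prove this on the scales where the excess energy
\[
e_L:=L^{1-d}\,\Eb\big[H(u;\overline{Q_L})-w\cdot N(Q_L,u_0)\big]
\]
is negligible, and then use the result to bound $e_L$. Note that
\[
\int_{I_L}N(Q_L,u_0)\,dt=N(Q_L,\ell_p)=(2L)^{d-1}(2L+1)p.
\]
So Proposition~\ref{prop:lower} and~\eqref{eq:coarea} give
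\begin{equation}\label{eq:excess}
0\le e_L\lesssim\Phi(Q_L,\ell_p)/|Q_L|-\tau(p).
\end{equation}
In particular $e_L\to0$ as $L\to\infty$.

\subsection{From energy to tilt}

Let $\Delta(q):=|q|-p\cdot q$. This function is non-negative, subadditive, positively homogeneous and $2$-Lipschitz, and $\Delta(p)=0$. For a power of two $r\le L$ let
\[
v_r(y):=r^{-d}\int_{y+[0,r]^d}\tilde u.
\]

\begin{lemma}\label{lem:tilt}
For powers of two $s\le r\le L$ we have $\Eb\int_{\R^d}\Delta(\nabla v_r)\lesssim L^{d-1}\big(e_L+\eps(r,s)\big)$.
\end{lemma}

\begin{proof}
A plaquette in $\overline{Q_L}$ lies in $\overline{B_x}$ for either $r^d$ or $(r+1)r^{d-1}$ values of $x$. So by~\eqref{eq:area}, the vector $r^{-d}\sum_xN(B_x,\bar u)$ is within $CL^{d-1}/r$ of $N(Q_L,u_0)$. Proposition~\ref{prop:lower} and~\eqref{eq:curved} then give
\[
c_0\,r^{-d}\sum_x\Delta\big(N(B_x,\bar u)\big)\le\Psi_r-w\cdot N(Q_L,u_0)+CL^{d-1}/r.
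\]
By Proposition~\ref{prop:fresh}, the $\Eb$-expectation of the right side is $\lesssim L^{d-1}(e_L+\eps(r,s))$.

It remains to compare $\nabla v_r(y)=r^{-d}D\tilde u(y+[0,r]^d)$ with $r^{-d}N(B_x,\bar u)$ for $y\in C_x$. Let $\check u$ equal $\bar u$ on $Q_L$ and $\tilde u$ outside. By~\eqref{eq:area}, replacing $\tilde u$ by $\check u$ changes $\nabla v_r$ by $\lesssim L^{d-1}/r$ in $L^1$. The measure $D\check u$ is a sum of three parts.

The first part lives on $\{p\cdot y=t\}\setminus\overline{Q_L}$. It is a non-negative multiple of $p$, and adding it cannot increase $\Delta$.

The second part lives on the surface of $Q_L$, within distance $\sqrt d$ of that hyperplane, and has bounded density. Averaged over $t$, its mass is $\lesssim L^{d-2}\le L^{d-1}/r$.

The third part is the restriction of $D\bar u$ to $\overline{Q_L}$. For $y\in C_x$, its values on $y+[0,r]^d$ and on $\overline{B_x}$ differ only through plaquettes within a bounded distance of the surface of $x+[0,r]^d$. By~\eqref{eq:area}, this causes an $L^1$ error $\lesssim L^{d-1}/r$.

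Since $1/r\le\eps(r,s)$, the lemma follows.
\end{proof}

\subsection{From tilt to height}

The point of the next lemma is that the constant does not depend on $R/r$.

\begin{lemma}\label{lem:height}
Let $r\le L$ be a power of two and let $R\ge r$. Then
\[
\beta(R)\lesssim\beta(3dr)+R\Big(L^{1-d}\int_{\R^d}\Delta(\nabla v_r)\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $v=v_r$. We show that the level sets of $v$ are close to translates of $\{\tilde u=1\}$, and also close to half-spaces.

Let $h$ be the indicator of a half-space $\{p\cdot y>a\}$, and let $v_h$ be obtained from $h$ as $v$ is from $\tilde u$. For $\lambda\in(0,1)$ we have $\one_{\{v_h>\lambda\}}=h(\cdot-b_\lambda)$. Here $b_\lambda$ is a multiple of $p$ that does not depend on $a$, and $|b_\lambda|\le\sqrt dr$. Given $y$, take $h$ to be optimal for $\ball(y,3dr)$. Using $\int_0^1|\one_{\{v>\lambda\}}-\one_{\{v_h>\lambda\}}|\,d\lambda=|v-v_h|$, we get
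\[
\int_0^1\int_{\ball(y,r)}\big|\one_{\{v>\lambda\}}-\tilde u(\cdot-b_\lambda)\big|\,d\lambda\le2\osc\big(\ball(y,3dr)\big).
\]
Let $G:=\int_0^1|\one_{\{v>\lambda\}}-\tilde u(\cdot-b_\lambda)|\,d\lambda$. Integrating over $y$ gives
\begin{equation}\label{eq:levelsets}
\int_{\R^d}G\lesssim L^{d-1}\beta(3dr).
\end{equation}

Next let $\nabla'v$ be the component of $\nabla v$ orthogonal to $p$, and let $G':=|\nabla'v|+(p\cdot\nabla v)_-$. Then $G'\lesssim(|\nabla v|\,\Delta(\nabla v))^{1/2}$. The function $G'$ vanishes outside $Q_{2L}$, and $\int_{Q_{2L}}|\nabla v|\lesssim L^{d-1}$. Hence
\begin{equation}\label{eq:tangential}
\int_{\R^d}G'\lesssim\Big(L^{d-1}\int_{\R^d}\Delta(\nabla v)\Big)^{1/2}.
\end{equation}

Let $Z_x$ be the cylinder centred at $x$ with axis parallel to $p$, whose radius and half-height are $(1+\sqrt d)R$. Average $v$ over the cross-sections of $Z_x$, and take the running maximum of these averages along the axis. This gives a non-decreasing function $V$ of $p\cdot y$, with values in $[0,1]$. By the Poincar\'e inequality on the cross-sections and the bound on the negative variation along the axis,
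\[
\int_{Z_x}|v-V|\lesssim R\int_{Z_x}G'.
\]
Each set $\{V>\lambda\}$ is a half-space with normal $p$, possibly trivial, and $\ball(x+b_\lambda,R)\subseteq Z_x$. So for every $\lambda\in(0,1)$,
\[
\osc\big(\ball(x,R)\big)\le\int_{Z_x}\big|\tilde u(\cdot-b_\lambda)-\one_{\{V>\lambda\}}\big|.
\]
Averaging over $\lambda$ yields $\osc(\ball(x,R))\lesssim\int_{Z_x}(G+RG')$. Now integrate over $x$, and use~\eqref{eq:levelsets} and~\eqref{eq:tangential}.
\end{proof}

\subsection{Induction on scales}

For a power of two $r$, let $s(r)$ be the largest power of two not exceeding $r^{9/20}$. We shall use the following observation, in which $M\ge1$:
\begin{equation}\label{eq:numbers}
\Eb\beta(3ds(r))\le M(3ds(r))^{13/20}\quad\Longrightarrow\quad\eps(r,s(r))\lesssim Mr^{-7/10}.
\end{equation}
It holds because $1-\frac9{20}\cdot\frac{13}{20}>\frac7{10}$ and $\frac12+\frac12\cdot\frac9{20}>\frac7{10}$. The second inequality is where we use $d\ge3$.

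\begin{lemma}\label{lem:induction}
For every $A\ge1$ there is a constant $M=M(A)$ with the following property. If $1\le R_*\le L$ and $e_L\le AR_*^{-7/10}$, then $\Eb\beta(R)\le MR^{13/20}$ for all $1\le R\le5dR_*$.
\end{lemma}

\begin{proof}
We choose a large $K\ge6d$ and then a large $M$. For $R\le K$ the claim follows from~\eqref{eq:trivial}, once $M$ is large in terms of $K$.

Now let $K<R\le5dR_*$, and suppose that the claim holds on $[1,R/2]$. Let $r$ be the largest power of two not exceeding $R/K$. Then $r\le R_*$ and $3ds(r)\le3dr\le R/2$. By Lemmas~\ref{lem:tilt} and~\ref{lem:height}, Jensen's inequality and~\eqref{eq:numbers},
\[
\Eb\beta(R)\le CMr^{13/20}+CR\big((A+M)r^{-7/10}\big)^{1/2}
\le C\Big(MK^{-13/20}+\sqrt{A+M}\,K^{7/20}\Big)R^{13/20}.
\]
Here $C$ does not depend on $A$, $K$ or $M$. Choose $K$ so that $CK^{-13/20}\le1/2$, and then $M$ so that $C\sqrt{A+M}\,K^{7/20}\le M/2$.
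\end{proof}

\subsection{Proof of Proposition~\ref{prop:flat}}

We claim that the box $B=[0,r)^d$ satisfies, for every power of two $r$,
\begin{equation}\label{eq:rate}
\Phi(B,\ell_p)\le r^d\big(\tau(p)+Cr^{-7/10}\big).
\end{equation}
Given this, we take $r=2L$ and use~\eqref{eq:excess} and stationarity to get $e_L\lesssim L^{-7/10}$. The proposition then follows from Lemma~\ref{lem:induction} with $R_*=L$.

To prove~\eqref{eq:rate} we fix $r$ and let $L\to\infty$. For large $L$ we have $e_L\le r^{-7/10}$. Lemma~\ref{lem:induction}, with $A=1$ and $R_*=r$, and~\eqref{eq:numbers} give $\eps(r,s(r))\lesssim r^{-7/10}$. By Proposition~\ref{prop:fresh} and~\eqref{eq:coarea},
\begin{equation}\label{eq:integrated}
\int_{I_L}\E\Psi_r\,dt\le\Phi(Q_L,\ell_p)+CL^dr^{-7/10}.
\end{equation}

Write $\bar u_t$ for $\bar u$ to display its dependence on $t$, and let $f:=\int_{I_L}\bar u_t\,dt-2dL$. Then $f=\ell_p$ on $Q_{2L}\setminus Q_L$. Let $X:=\Z^d\cap Q_{L+2r}$. For $z\in\partial B$ and large $L$, the set $X+z$ contains $\Z^d\cap Q_L$ and is contained in $Q_{2L}$. So the sum $\sum_{x\in X}(f-\ell_p)(x+z)$ does not depend on $z\in\partial B$. In other words, the average of $f(\cdot+x)$ over $x\in X$ equals $\ell_p$ plus a constant on $\partial B$. Convexity, homogeneity and stationarity of $\Phi$ now give, for every realization,
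\[
\Phi(B,\ell_p)\le\frac1{|X|}\sum_{x\in X}\Phi(B+x,f)\le\frac1{|X|}\int_{I_L}\sum_{x\in X}\Phi(B+x,\bar u_t)\,dt.
\]

Extending a minimizer on $B_x$ by $\bar u_t$ shows that
\[
\Phi(B+x,\bar u_t)\le\Phi(B_x,\bar u_t)+\Lambda|D\bar u_t|\big((\overline B+x)\setminus\overline{B_x}\big).
\]
The last term involves two kinds of plaquettes. Those between two cells outside $Q_L$ contribute $\lesssim r^{d+1}L^{d-1}$, after summing over $x$ and integrating over $t$. Those on the surface of $Q_L$ appear only when $B+x$ touches $Q_L$ from outside. Each of them then appears for $\lesssim r^{d-1}$ values of $x$, so by~\eqref{eq:area} they contribute $\lesssim r^{d-1}L^d$. Taking expectations and using~\eqref{eq:integrated}, we obtain
\[
\Phi(B,\ell_p)\le\frac{r^d}{|X|}\Big(\Phi(Q_L,\ell_p)+CL^dr^{-7/10}+CrL^{d-1}\Big).
\]
Letting $L\to\infty$ proves~\eqref{eq:rate}.\qed

\section{A central geometric argument}\label{sec:geometric}

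For the rest of the paper we set
\[
\kappa:=\frac{33}{50},\qquad\text{so that}\qquad\frac{13}{20}<\kappa<\frac23\quad\text{and}\quad\frac\kappa{1-\kappa}=\frac{33}{17}.
\]
We shall bound the overlap of two families of surfaces with different normals. The statement is deterministic. Given $A\ge1$, call a set $S\subseteq\Z^d\cap Q_L$ a {\bf $(p,t)$-sheet} if
\begin{enumerate}[\quad (i)]
\item $|p\cdot z-t|\le AL^\kappa$ for all $z\in S$;
\item $|p\cdot(z-z')|\le A|z-z'|^\kappa$ for all $z,z'\in S$;
\item every cube of side $R\ge1$ contains at most $AR^{d-1}$ points of $S$.
\end{enumerate}

\begin{prop}\label{prop:kakeya}
Let $p,q\in S^{d-1}$ with $0<|p-q|\le1$. For $t\in\R$, let $S_t$ be a $(p,t)$-sheet and $S_t'$ a $(q,t)$-sheet, depending measurably on $t$. Then
\[
\iint|S_t\cap S'_{t'}|\,dt\,dt'\le C(A)\,L^d\,|p-q|^{-33/17}.
\]
\end{prop}

\begin{proof}
Constants in this proof may depend on $A$. Let $\theta=|p-q|$ and $R=\theta^{-1/(1-\kappa)}$. By (i), the intersection is empty unless $|t|\lesssim L$ and $|t-t'|\lesssim\theta L+L^\kappa$. The set of such pairs $(t,t')$ has measure $\lesssim L(\theta L+L^\kappa)$.

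Suppose first that $R\ge L$, that is, $\theta L\le L^\kappa$. By (iii) the intersection has $\lesssim L^{d-1}$ points. So the integral is $\lesssim L^{d+\kappa}\le L^dR^\kappa$, and $R^\kappa=\theta^{-33/17}$.

Suppose next that $R<L$. Let $\pi$ be the orthogonal projection onto the $(d-2)$-dimensional space orthogonal to $p$ and $q$. For $z,z'\in S_t\cap S'_{t'}$, property (ii) for both sheets gives
\[
|z-z'|\lesssim|\pi(z-z')|+\theta^{-1}|z-z'|^\kappa.
\]
Since $\theta^{-1}=R^{1-\kappa}$, it follows that $|\pi(z-z')|\le R$ implies $|z-z'|\lesssim R$. The intersection is therefore covered by $\lesssim(L/R)^{d-2}$ cubes of side $CR$. By (iii) it has $\lesssim L^{d-2}R$ points. So the integral is $\lesssim\theta L^2\cdot L^{d-2}R=L^dR^\kappa$.
\end{proof}

\section{Existence of non-constant ground states}\label{sec:existence}

\subsection{Minimal surfaces contain large sheets}

Let $p\in\curv(c_0)$ and $t\in I_L$. Given $A\ge1$, let $S_{p,t}$ be the set of $z\in\Z^d\cap Q_{L/2}$ such that the cell $C_z$ is marked, $|p\cdot z-t|\le AL^\kappa$, and
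\begin{equation}\label{eq:flatpoint}
\int_{z+Q_r}\big|\tilde u(y)-\one_{\{p\cdot(y-z)>0\}}\big|\,dy\le Ar^{d-1+\kappa}\quad\text{for all }1\le r\le L.
\end{equation}
For $t\notin I_L$ let $S_{p,t}$ be empty.

\begin{lemma}\label{lem:sheets}
There are $A$ and $c>0$ such that, for all large $L$ and all $p\in\curv(c_0)$, we have $\Eb|S_{p,t}|\ge cL^{d-1}$. Moreover, $S_{p,t}$ is always a $(p,t)$-sheet, with constant $CA$.
\end{lemma}

\begin{proof}
Let $\mathcal I$ be the set of $z\in\Z^d\cap Q_{L/2}$ for which $C_z$ is marked. For such $z$, the function $u$ is not constant on $3C_z$. By the two parts of Lemma~\ref{lem:density},
\begin{equation}\label{eq:count}
\text{a cube of side $R\ge1$ contains $\lesssim R^{d-1}$ points of $\mathcal I$.}
\end{equation}
This gives (iii), and (i) holds by definition.

For (ii), let $z\neq z'$ be in $S_{p,t}$ and put $r=\|z-z'\|_\infty$. The cube $\frac12(z+z')+Q_{r/2}$ lies in both $z+Q_r$ and $z'+Q_r$. Within it, the half-spaces with normal $p$ through $z$ and through $z'$ differ on a set of volume at least $cr^{d-1}|p\cdot(z-z')|$. So~\eqref{eq:flatpoint} gives $|p\cdot(z-z')|\lesssim Ar^\kappa$.

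We turn to the lower bound. With probability bounded below we have $|t|\le L/4$. By Theorem~\ref{thm:rough}, with probability tending to one $u$ differs from $\one_{\{p\cdot y>t\}}$ on a part of $Q_L$ of volume at most $L^{d-1+\kappa}$. When both events occur and $L$ is large, $\{u=0\}$ and $\{u=1\}$ each fill a fixed fraction of $Q_{L/2}$. The relative isoperimetric inequality and Lemma~\ref{lem:density}(a) then give $|\mathcal I|\ge cL^{d-1}$. Hence
\begin{equation}\label{eq:many}
\Eb|\mathcal I|\ge cL^{d-1}.
\end{equation}

It remains to show that few points of $\mathcal I$ have to be discarded. Let $r_0$ be a large power of two. For a power of two $r\in[r_0,L]$ put $h=\lceil r^\kappa\rceil$. For $D\in\dyad_r$, let $a_D$ attain the minimum in $\osc(5D)$. Call $z\in\mathcal I\cap D$ {\bf $r$-bad} if
\[
\osc(5D)>r^{d-1}h\qquad\text{or}\qquad|p\cdot z-a_D|>3dh.
\]
We claim that $D$ contains $\lesssim\osc(5D)/h$ such points. If the first condition holds, this follows from~\eqref{eq:count}.

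If $z$ satisfies the second condition, then the $h$-neighbourhood of $3C_z$ lies in $5D\cap Q_L$ and on one side of the hyperplane $\{p\cdot y=a_D\}$. By Lemma~\ref{lem:density}(b), $u$ differs from $\one_{\{p\cdot y>a_D\}}$ on a subset of this neighbourhood of volume at least $ch^d$. By~\eqref{eq:count}, each point of $\R^d$ lies in $\lesssim h^{d-1}$ of these neighbourhoods. This proves the claim.

By~\eqref{eq:cubes} and Proposition~\ref{prop:flat}, the expected number of $r$-bad points is therefore
\[
\lesssim L^{d-1}r^{13/20-\kappa}=L^{d-1}r^{-1/100}.
\]
The same argument, with Theorem~\ref{thm:rough} in place of~\eqref{eq:cubes}, shows that the expected number of $z\in\mathcal I$ with $|p\cdot z-t|>3d\lceil L^\kappa\rceil$ is $\lesssim L^{d-1-1/100}$. Sum these bounds over $r$. If $r_0$ is a large enough constant and $L\ge r_0$, then the total is at most half of the bound in~\eqref{eq:many}.

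Finally, if $z\in D$ is not $r$-bad, then $z+Q_r\subseteq5D$, and the integral in~\eqref{eq:flatpoint} is $\lesssim r^{d-1}h$. So all the remaining points belong to $S_{p,t}$, provided that $A$ is large in terms of $r_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

For a finite measure $m$ on $S^{d-1}$, write $|m|$ for its mass and
\[
\mathcal E_\sigma(m):=\iint|p-q|^{-\sigma}\,m(dp)\,m(dq).
\]
We use Frostman's theorem~\cite[Chapter~8]{Mattila}. A compact set of dimension greater than $\sigma$ carries a probability measure with $\mathcal E_\sigma<\infty$. Conversely, a set that carries such a measure has dimension at least $\sigma$.

Fix $0<\sigma<\dim(\curv\cap O)-33/17$. Since $\curv$ is a countable union of the compact sets $\curv(c_0)$, there are $c_0>0$, a compact set $K\subseteq\curv(c_0)\cap O$ of diameter at most one, and a probability measure $\nu$ on $K$, such that $\mathcal E_{\sigma+33/17}(\nu)<\infty$. Take $A$ from Lemma~\ref{lem:sheets}. For $z\in\Z^d\cap Q_{L/2}$ define a random measure on $K$ by
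\[
m_z(dp):=\mathrm{Leb}\{t:z\in S_{p,t}\}\,\nu(dp).
\]
By Lemma~\ref{lem:sheets} and Proposition~\ref{prop:kakeya} there are $c_2,C_2>0$ such that, for all large $L$,
\begin{equation}\label{eq:moments}
\E\sum_z|m_z|\ge c_2L^d\qquad\text{and}\qquad\sum_z\mathcal E_\sigma(m_z)\le C_2L^d.
\end{equation}
Also $|m_z|^2\le\mathcal E_\sigma(m_z)$, because $K$ has diameter at most one.

Let $\delta:=c_2/(2+2C_2)$. Call $z$ {\bf good} if $|m_z|\ge\delta$ and $\mathcal E_\sigma(m_z)\le\delta^{-2}$. There are $L^d$ points $z$ in all. So those with $|m_z|<\delta$ contribute at most $\delta L^d$ to $\sum_z|m_z|$. Those with $\mathcal E_\sigma(m_z)>\delta^{-2}$ satisfy $|m_z|\le\delta\,\mathcal E_\sigma(m_z)$, and contribute at most $\delta C_2L^d$. A good point has $|m_z|\le1/\delta$. It follows from~\eqref{eq:moments} that the expected number of good points is at least $\delta c_2L^d/2$. Hence, for each large $L$, some $z$ is good with probability at least $\delta c_2/2$.

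For $z\in\Z^d$, let $\normals_L(z)$ be the set of $p\in K$ for which there is a ground state $u'$ in the interior of $z+Q_{L/2}$ with
\[
\int_{z+Q_r}\big|u'(y)-\one_{\{p\cdot(y-z)>0\}}\big|\,dy\le Ar^{d-1+\kappa}\quad\text{for all }1\le r\le L/2.
\]
These sets decrease with $L$, and they are compact by Section~\ref{sec:compact}. Let $F_L(z)$ be the event that $\normals_L(z)$ carries a measure of mass at least $\delta$ with $\mathcal E_\sigma\le\delta^{-2}$. Since $\mathcal E_\sigma$ is weakly lower semicontinuous, Section~\ref{sec:compact} also shows that $F_L(z)$ is a closed condition on $\rho$. In particular it is measurable.

For $z\in\Z^d\cap Q_{L/2}$ we have $z+Q_{L/2}\subseteq Q_L$, so $m_z$ is carried by $\normals_L(z)$. Thus $F_L(z)$ occurs when $z$ is good. By stationarity, $\P(F_L(0))\ge\delta c_2/2$ for all large powers of two $L$. These events decrease with $L$, so the event $F(0):=\bigcap_LF_L(0)$ has positive probability. Define $F(z)$ in the same way. By ergodicity, almost surely $F(z)$ occurs for some $z$.

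On $F(z)$, take a weak subsequential limit of the measures that witness the events $F_L(z)$. It is a non-zero measure with $\mathcal E_\sigma<\infty$, carried by $\bigcap_L\normals_L(z)$. So this set has dimension at least $\sigma$.

Let $p$ be any point of this set. By Section~\ref{sec:compact} and a diagonal argument, the corresponding ground states in the boxes $z+Q_{L/2}$ have a subsequential limit $u'$. This limit is a ground state in $\R^d$, and it satisfies the displayed bound for all $r\ge1$. Since $\kappa<2/3$, it has normal $p$. Therefore $\dim(\normals\cap O)\ge\sigma$ almost surely. Letting $\sigma$ increase along a sequence completes the proof.\qed

\subsection{Proof of Theorems~\ref{thm:isotropic} and~\ref{thm:lattice}}

Under {\bf A2} we have~\eqref{eq:isotropy}, and $d-1\ge2>33/17$. We apply Theorem~\ref{thm:general} to each set $O$ in a countable base of $S^{d-1}$. In the lattice model we rescale the couplings so that {\bf A1} holds, and apply Theorem~\ref{thm:general} with $O=S^{d-1}$. In both cases $\normals$ has positive dimension, and is therefore uncountable. Different normals belong to different ground states, none of which is constant.\qed

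\section{Open problems}\label{sec:open}

The lattice theorem is conditional, and the most immediate problem is to remove its assumption. By Theorem~\ref{thm:general} and Remark~\ref{rem:curvature}, in three dimensions it would suffice to show that $\tau$ is $C^{1,\alpha}$ for some $\alpha>33/34$.

\begin{question}
Does the lattice model satisfy $\dim\curv>33/17$ for every continuous coupling distribution?
\end{question}

Our exponents are not sharp. If the roughness exponent is $\xi$, then the heuristic in the introduction suggests that $\dim\normals=d-1-\xi/(1-\xi)$. For $d=3$ this is about $1.3$.

\begin{question}
Let $d=3$. Is it true, for non-degenerate disorder, that $\P(p\in\normals)=0$ for every $p\in S^2$? What is the dimension of $\normals$? Does every non-constant ground state have an asymptotic normal?
\end{question}

The surfaces that we construct select their own direction. The same mechanism may be at work in other settings.

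\begin{question}
Does the three-dimensional disordered ferromagnet have Gibbs states at low positive temperature that are not mixtures of the plus and minus states?
\end{question}

\begin{question}
For which $1<k<d-1$ does an isotropic random metric on $\R^d$ contain infinite area minimizing surfaces of dimension $k$?
\end{question}

\end{document}
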